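\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{ques}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\fr}{fr}

\title[Failure of residual finiteness]{Failure of residual finiteness for symplectic mapping class groups of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

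\begin{document}

\begin{abstract}
We prove that the symplectic mapping class group of a closed simply-connected symplectic $4$-manifold need not be residually finite, nor linear over any field. The proof combines the period map of a surface singularity with Deligne's theorem on central extensions of arithmetic groups. It produces Lagrangian spheres whose Dehn--Seidel twists have infinite order, yet have order at most four in every finite quotient. The examples include: (1) Every polarized $K3$ surface of sufficiently large degree. In these degrees the fundamental group of the moduli stack is not residually finite either. (2) Arbitrarily small deformations of any closed symplectic $4$-manifold containing the Milnor fiber of $x^2+y^3+z^7$, such as a smooth surface of degree at least four in $\mathbb{CP}^3$.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the symplectic mapping class group $\pi_0\Symp(X,\omega)$ of a closed symplectic $4$-manifold comes from Lagrangian spheres. Each such sphere $L$ has a \emph{Dehn--Seidel twist} $\tau_L$, whose square is smoothly trivial but is often symplectically non-trivial \cite{Sei}. These twists obey the same braid relations as Dehn twists on a surface, which invites a comparison with the classical mapping class groups.

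In this article we show that one basic property of the classical groups, residual finiteness, is lost in dimension four. We find twists of infinite order whose fourth powers \emph{lie in every finite-index subgroup} (Theorem~\ref{thm:main}). This happens on a large class of $4$-manifolds, including all polarized $K3$ surfaces of large degree (Theorem~\ref{thm:K3}).

Our construction is related to the \emph{spin number} of a homologically trivial product of Dehn twists, introduced by Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM}. They use its parity to obstruct smooth isotopies in closed $4$-manifolds containing the Milnor fiber of $x^2+y^3+z^7$. We use the same Milnor fiber to force relations in finite quotients.

\subsection{Residual finiteness of symplectic mapping class groups}

The \emph{finite residual} $\fr(G)$ of a group $G$ is the intersection of its finite-index subgroups, and $G$ is \emph{residually finite} if $\fr(G)=1$. Mapping class groups of closed oriented surfaces are residually finite \cite{Gro}. Smith lists this among the features of those groups that suggest questions about symplectic mapping class groups in higher dimensions \cite[\S2.1]{Smith}; see also \cite{Kea}. We consider the simply-connected case, where no pathology can be imported from the fundamental group:

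\begin{ques}\label{ques}
Is $\pi_0\Symp(X,\omega)$ residually finite for every closed simply-connected symplectic $4$-manifold $(X,\omega)$?
\end{ques}

The computations for positive rational surfaces lead to braid groups of the sphere \cite{LLW}, which are residually finite. For $K3$ surfaces, Sheridan--Smith \cite{SS}, Smirnov \cite{Smirnov} and Mu\~noz-Ech\'aniz \cite{Mun} have shown that the smoothly trivial part of $\pi_0\Symp(X,\omega)$ can be infinitely generated. These results do not decide Question~\ref{ques}. Its analogue for diffeomorphisms in high dimensions was answered negatively by Krannich--Randal-Williams \cite{KRW}; in their examples the finite residual is a finite group arising from exotic spheres.

Let $(M,\omega_0)$ be the Milnor fiber of $x^2+y^3+z^7$, regarded as a Liouville domain. We say that $(X,\omega)$ \emph{contains} $M$ if $(M,c\,\omega_0)$ embeds symplectically in it for some $c>0$. By the Liouville flow, this does not depend on the compact model chosen for $M$. We answer Question~\ref{ques} in the \emph{negative}:

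\begin{thm}\label{thm:main}
Let $(X,\omega)$ be a closed symplectic $4$-manifold containing $M$. There are a closed $2$-form $\eta$ with integral class, supported in $M$, and Lagrangian spheres $L_1,L_2\subset M$ disjoint from its support, such that for all sufficiently small $\eps>0$ the following hold in $\pi_0\Symp(X,\omega+\eps\eta)$.
\begin{enumerate}
\item The elements $\tau_{L_1}^4$ and $\tau_{L_2}^4$ generate a free group of rank two.
\item This free group lies in every finite-index subgroup, and in the kernel of every finite-dimensional linear representation over any field.
\end{enumerate}
The bound on $\eps$ depends only on $\omega|_M$.
\end{thm}

Thus the finite residual contains a non-abelian free group, all of whose elements are smoothly isotopic to the identity. The hypothesis is often satisfied:

\begin{corollary}\label{cor:examples}
Let $(X,\omega)$ be a smooth surface of degree at least $4$ in $\mathbb{CP}^3$ with the Fubini--Study form, or an elliptic surface $E(n)$, $n\ge2$, with a suitable K\"ahler form. There are symplectic forms $\omega'$ arbitrarily close to $\omega$ for which $\pi_0\Symp(X,\omega')$ is neither residually finite nor linear.
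\end{corollary}

\subsection{Polarized $K3$ surfaces}

On a $K3$ surface, the deformed forms of Theorem~\ref{thm:main} include standard ones. A \emph{polarized $K3$ surface of degree $2d$} is a $K3$ surface with a primitive ample class of square $2d$. We give it a K\"ahler form in this class. The moduli stack $\mathcal M_{2d}$ of such surfaces is connected, so the resulting symplectic manifold depends only on $d$.

\begin{thm}\label{thm:K3}
For all sufficiently large $d$:
\begin{enumerate}
\item A polarized $K3$ surface $(X,\omega)$ of degree $2d$ contains Lagrangian spheres $L_1,L_2$ for which both conclusions of Theorem~\ref{thm:main} hold in $\pi_0\Symp(X,\omega)$.
\item The orbifold fundamental group $\pi_1(\mathcal M_{2d})$ is not residually finite.
\end{enumerate}
\end{thm}

\begin{remark}
The method requires the symplectic form to be non-exact on $M$, where $c_1$ vanishes. It therefore says nothing about forms whose class is proportional to $c_1$, such as the undeformed Fubini--Study form in degree at least $5$. It also leaves open the $K3$ surfaces of small degree.
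\end{remark}

\subsection{Relations in finite quotients}

Theorem~\ref{thm:main}(2) comes from a statement about $M$ alone. Write $\Symp(M,\partial M;\omega)$ for the group of symplectomorphisms equal to the identity near $\partial M$. In \S\ref{ss:period} we fix an embedded $A_3$ Milnor fiber $W\subset M$, with its standard chain of Lagrangian spheres $L_1,L_2,L_3$.

\begin{thm}\label{thm:local}
There are a closed $2$-form $\eta$ supported in $\operatorname{int}M\setminus W$ with primitive integral class, a finitely presented group $G$, and an element $\gamma\in\fr(G)$ with the following property. For all sufficiently small $\eps>0$ there is a homomorphism
\[
G\longrightarrow\pi_0\Symp(M,\partial M;\omega_0+\eps\eta)
\quad\text{with}\quad \gamma\longmapsto\tau_{L_1}^4 .
\]
\end{thm}

\subsection{Outline and Comments}

Since $b^+(M)=2$, the spin number of a relation among vanishing cycles of $M$ is an integer. It is a class in $\pi_1(\E)\cong\Z$, where $\E$ is the space of positive $2$-frames in $H_2(M;\R)$. A computation in \cite[\S2.4]{KLMM} shows that the $42$nd power of the Milnor monodromy has spin number $\pm1$. Under the period map this relation becomes, up to orientation, the loop $\delta$ that rotates a frame once. Squared Dehn--Seidel twists become meridians of codimension-two walls in $\E$, indexed by the classes $r$ of square $-2$.

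Deform the symplectic form in the direction of a class $h$. By Seidel's fragility theorem \cite{Sei}, the meridians of the walls with $r\cdot h\neq0$ then act trivially, so these walls can be filled in. We choose $h$ so that the remaining walls are sparse. More precisely, we find rational subspaces $T_0,T_1$ of signature $(2,3)$ such that the frames in $T_0$ avoid all remaining walls, while the frames in $T_1$ lie in one wall and avoid the others. Let $\mu$ be the meridian of that wall.

For each $T_i$, the space of frames in $T_i$ defines a central extension by $\Z$ of an arithmetic subgroup of $\Sp_4$. Deligne \cite{Del} proved that the square of the central generator dies in every finite quotient. This generator maps to $\delta$ for $T_0$, and to $\delta\mu^{-1}$ for $T_1$. Hence $\mu^2$, which acts as $\tau_{L_1}^4$, dies in every finite quotient. Using two subspaces eliminates $\delta$, whose behavior in a closed manifold depends on the embedding of $M$.

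Applying Deligne's phenomenon to the normal circle of a totally geodesic divisor is an idea of Toledo \cite{Tol}, and Theorem~\ref{thm:K3}(2) follows his argument closely. Deligne's theorem is also the source of the examples in \cite{KRW}.

It remains to see that the twists survive in $X$. For $K3$ surfaces, every Dehn--Seidel twist has infinite order by \cite{Mun}. To treat all $X$ in Theorem~\ref{thm:main}, we transfer the Floer-theoretic computation of Khovanov--Seidel \cite{KS} from $W$ to $X$, by neck stretching and the displacement argument of Chekanov \cite{Che} and Oh \cite{Oh}.

Section~\ref{s:spin} contains the arithmetic part of the argument. Section~\ref{s:deform} studies the deformation of the symplectic form, and Section~\ref{s:floer} the non-triviality of the twists. Theorems~\ref{thm:main} and~\ref{thm:local} are proved in Section~\ref{s:proof}. Corollary~\ref{cor:examples} and Theorem~\ref{thm:K3} are proved in Section~\ref{s:examples}.

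\section{The period map and Deligne's extension}\label{s:spin}

If a discrete group $G$ acts on a connected manifold $Y$, we write $\pi_1^G(Y)$ for the fundamental group of the homotopy quotient. It is an extension of $G$ by $\pi_1(Y)$, functorial for equivariant maps. We will often use that a group homomorphism carries the finite residual into the finite residual.

\subsection{The period map}\label{ss:period}

The lattice $\Lambda=H_2(M;\Z)$ is isomorphic to $U\oplus U\oplus E_8$, where $U$ is the hyperbolic plane and $E_8$ is negative definite. It is unimodular, so we identify it with $H^2(M;\Z)$ and $H^2(M,\partial M;\Z)$. A \emph{root} is a lattice vector of square $-2$.

Let $\E\subset\Lambda_{\CC}$ be one of the two components of the open set of vectors $w=a+ib$ such that $(a,b)$ is a basis of a positive definite plane. It is a principal $GL_2^+(\R)$-bundle over the contractible space of positive planes. Let $\Gamma\subset O(\Lambda)$ be the subgroup preserving $\E$. The \emph{wall} of a root $r$ is $\E_r=\{w\in\E: w\cdot r=0\}$. The walls form a locally finite family of connected complex hypersurfaces. Denote their complement by $\E^\circ$.

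Let $S=\CC^{11}$ be the space of polynomials
\[
f_s=x^2+y^3+z^7+y\sum_{i=0}^4a_iz^i+\sum_{j=0}^5b_jz^j ,
\]
and let $S^\circ$ be the complement of the discriminant, that is, the set where $\{f_s=0\}$ is smooth.

\begin{theorem}[Brieskorn \cite{Bri}, Looijenga \cite{Loo}; see also {\cite[\S\S3--4]{HU}}]\label{thm:period}
The homological monodromy group of the family over $S^\circ$ is $\Gamma$. For the appropriate component $\E$, the periods of the residue form $dx\,dy\,dz/df_s$ identify the associated $\Gamma$-covering of $S^\circ$ equivariantly with $\{w\in\E^\circ:w^2=0\}$. Meridians of $\E_r$ correspond to squares of those meridians of the discriminant whose vanishing class is $\pm r$.
\end{theorem}

The inclusion of $\{w\in\E^\circ:w^2=0\}$ in $\E^\circ$ is a homotopy equivalence, because $\CC^*\subset GL_2^+(\R)$ is one. Hence $\pi_1(S^\circ)=\pi_1^\Gamma(\E^\circ)$. Weighted scaling contracts $S$ into a small ball and preserves $S^\circ$, and over such a ball the family of boundaries of Milnor fibers is trivial. Symplectic parallel transport therefore gives the usual monodromy homomorphism
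\begin{equation}\label{eq:rho}
\rho:\pi_1^\Gamma(\E^\circ)\longrightarrow\pi_0\Symp(M,\partial M;\omega_0),
\end{equation}
which covers the action of $\Gamma$ on $\Lambda$. By the symplectic Picard--Lefschetz theorem \cite[\S1c]{Sei}, $\rho$ sends each meridian of $\E_r$ to $\tau_L^2$ for a vanishing cycle $L$ of class $\pm r$. Every vanishing cycle occurs in this way.

We call the map $\Delta:\pi_1(\E^\circ)\to\pi_1(\E)\cong\Z$ the \emph{spin number}. Up to homotopy in $\E$, a meridian of the discriminant lifts to a path that runs to a wall and continues along its own mirror image. So $\Delta$ is, up to sign, the invariant of \cite{KLMM} for relations among vanishing cycles. Let
\[
\delta=[\theta\mapsto e^{i\theta}w]\in\pi_1(\E^\circ).
\]
Then $\Delta(\delta)$ is a generator. The scalar action commutes with $\Gamma$, so $\delta$ is central in $\pi_1^\Gamma(\E^\circ)$ and is compatible with changes of basepoint.

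Finally, we choose $W$. The surface $x^2+y^3-3y+2+z^4+z^7=0$ belongs to $S$. Its only singular point is $(0,1,0)$, of type $A_3$, and the parameters $b_0,b_1,b_2$ deform this point versally. Its Milnor fiber gives a symplectic embedding $W\subset\operatorname{int}M$. The standard chain $L_1,L_2,L_3\subset W$ consists of vanishing cycles of the family over $S$. Put $A=[L_1]$, and fix a meridian $\mu$ of $\E_A$ with
\begin{equation}\label{eq:mu}
\rho(\mu)=\tau_{L_1}^2 .
\end{equation}

\subsection{Deligne's theorem}

Recall that $\pi_1\Sp_4(\R)\cong\Z$. Let $\zeta$ be a generator, viewed as a central element of the universal cover.

\begin{theorem}[Deligne \cite{Del}]\label{thm:deligne}
Every finite-index subgroup of the preimage of $\Sp_4(\Z)$ in the universal cover of $\Sp_4(\R)$ contains $\zeta^2$.
\end{theorem}

Call a subspace $T\subset\Lambda_\Q$ \emph{split} if it is non-degenerate of signature $(2,3)$ and contains a totally isotropic rational plane. Put $\E(T)=\E\cap T_{\CC}$, and let $\Gamma_T\subset\Gamma$ be the pointwise stabilizer of $T^\perp$.

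\begin{lemma}\label{lem:GT}
For each split $T$ there are a finitely presented group $G_T$, an element $\zeta_T\in G_T$ with $\zeta_T^2\in\fr(G_T)$, and a homomorphism $G_T\to\pi_1^{\Gamma_T}(\E(T))$ sending $\zeta_T$ to the loop $\theta\mapsto e^{i\theta}w$.
\end{lemma}

\begin{proof}
After multiplying its form by a positive rational number, $T$ is isometric to the primitive part of $\bigwedge^2\Q^4$ with the wedge pairing. This gives a homomorphism $\Sp_4\to SO(T)\subset SO(\Lambda_\Q)$ defined over $\Q$. Some finite-index subgroup $G'\subset\Sp_4(\Z)$ preserves $\Lambda$. Since $\Sp_4(\R)$ is connected, $G'$ maps to $\Gamma_T$.

The subgroup $U(2)\subset\Sp_4(\R)$ preserves a positive plane in $T_\R$, spanned by the real and imaginary parts of the complex volume element. It rotates this plane through the determinant. Hence an orbit map $\Sp_4(\R)\to\E(T)$ is an isomorphism on $\pi_1$. This map is $G'$-equivariant, so it induces
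\[
G_T:=\pi_1^{G'}(\Sp_4(\R))\longrightarrow\pi_1^{\Gamma_T}(\E(T)).
\]
The group $G_T$ is the preimage of $G'$ in the universal cover. It is finitely presented because $G'$ is. Take $\zeta_T=\zeta^{\pm1}$ and apply Theorem~\ref{thm:deligne}.
\end{proof}

\subsection{Avoiding the walls}

Write $r_T$ for the orthogonal projection of $r$ to a split subspace $T$. The orthogonal complement of a positive plane in $T_\R$ is negative definite, and every negative vector lies in such a complement. Therefore
\begin{equation}\label{eq:meet}
\E_r\cap\E(T)\neq\emptyset\iff r_T=0\ \text{ or }\ r_T^2<0 .
\end{equation}

\begin{proposition}\label{prop:lattice}
There are a primitive $h\in\Lambda$ orthogonal to $[L_1],[L_2],[L_3]$ and split subspaces $T_0,T_1\subset h^\perp$, with $T_1\perp A$, such that for every root $r\perp h$:
\begin{enumerate}
\item $\E_r$ does not meet $\E(T_0)$;
\item $\E_r$ does not meet $\E(T_1)$, unless $r=\pm A$.
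\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: a six-dimensional subspace with few roots.} All roots of $\Lambda$ are equivalent under $O(\Lambda)$ \cite[\S4]{HU}, so we may choose the splitting $\Lambda=U\oplus U\oplus E_8$ with $A\in E_8$. Let $e_1,f_1$ and $e_2,f_2$ be the standard isotropic bases of the two copies of $U$.

The orthogonal complement of $A$ in $E_8/11E_8$ is a non-degenerate $7$-dimensional quadratic space over $\mathbb F_{11}$. It therefore contains a totally isotropic $3$-space. Lift a basis of the latter to $x_1,x_2,x_3\in E_8$, and let $V\subset\Lambda_\Q$ be spanned by
\[
e_1,\quad e_2,\quad 11f_1+x_1,\quad 11f_2+x_2,\quad x_3,\quad A .
\]
The isotropic plane $I=\langle e_1,e_2\rangle$ pairs non-degenerately with the span of the next two vectors. The space $(V\cap I^\perp)/I\cong\langle x_3,A\rangle$ is negative definite. So $V$ has signature $(2,4)$.

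The six vectors are independent modulo $11$, so they generate a subgroup of index prime to $11$ in $V\cap\Lambda$. Let $\ell:V\cap\Lambda\to\mathbb F_{11}$ be the coefficient of $A$. All products among the six vectors, except $A^2$, are divisible by $11$. Hence
\[
v\cdot v'\equiv-2\ell(v)\ell(v')\pmod{11}\qquad(v,v'\in V\cap\Lambda).
\]
In particular $\ell(r)=\pm1$ for every root $r\in V$. Set
\[
u_0=2A+e_1,\qquad u_1=A,\qquad T_i=V\cap u_i^\perp .
\]
Since $u_0^2=-8$, $u_1^2=-2$ and $I\subset T_i$, both $T_i$ are split. A root $r\in V$ satisfies $r\cdot u_0\equiv\pm4$ and $r\cdot u_1\equiv\pm2$ modulo $11$. Thus $|r\cdot u_0|\ge4$ and $|r\cdot u_1|\geq2$, which gives
\[
r_{T_i}^2=-2+\frac{(r\cdot u_i)^2}{|u_i^2|}\ge0 .
\]
By \eqref{eq:meet}, $\E_r$ can meet $\E(T_i)$ only if $r\in\Q u_i$. As $u_0$ is primitive of square $-8$, this forces $i=1$ and $r=\pm A$. So (1) and (2) hold for the roots in $V$.

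\textit{Step 2: the roots outside $V$.} Suppose that $r\notin V$ is a root and $\E_r$ meets $\E(T_i)$. By \eqref{eq:meet}, the component of $r$ in the negative definite space $T_i^\perp$ has square at least $-2$. So its component in $V^\perp\subset T_i^\perp$ has square in $[-2,0)$. The projection of $\Lambda$ to $V^\perp$ is a definite lattice. Hence these components form a finite set $F\subset V^\perp\setminus\{0\}$.

\textit{Step 3: choice of $h$.} Let $P$ be the orthogonal complement of $A$ in the span of $[L_1],[L_2],[L_3]$. It is a non-degenerate plane in the $11$-dimensional space $A^\perp$. For $v\in F$, the space $T_1+\Q v\subset A^\perp$ has dimension $6$. The condition
\[
gP\cap(T_1+\Q v)=0\quad\text{for all }v\in F
\]
is Zariski open in $g\in SO(A^\perp)$. It is non-empty, because over $\CC$ the orbit of $P$ is the dense set of non-degenerate planes. Since $A^\perp$ has signature $(2,9)$, Borel's density theorem provides such a $g$ which extends to an isometry of $\Lambda$ fixing $A$.

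Replace $V,T_0,T_1,F$ by their images under $g^{-1}$. Then no $v\in F$ lies in $V+P$. Indeed, such a $v$ is orthogonal to $A$, so it would lie in $T_1+P$, hence in $T_1$, contrary to $v\in V^\perp\setminus\{0\}$. We can therefore choose a primitive $h\in\Lambda$ orthogonal to $V+P$ and to no element of $F$. By Step 2, a root $r\perp h$ whose wall meets some $\E(T_i)$ lies in $V$. Step 1 finishes the proof.
\end{proof}

\subsection{A meridian whose square lies in the finite residual}

Fix $h,T_0,T_1$ as in Proposition~\ref{prop:lattice}. Let $\Gamma_h\subset\Gamma$ be the stabilizer of $h$, and put
\[
\E^h=\E\setminus\bigcup_{r\perp h}\E_r,\qquad B_h=\pi_1^{\Gamma_h}(\E^h).
\]
We keep the names $\delta$ and $\mu$ for the images of these loops in $B_h$.

\begin{proposition}\label{prop:group}
There are a finitely presented group $G$, an element $\gamma\in\fr(G)$, and a homomorphism $G\to B_h$ sending $\gamma$ to $\mu^2$.
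\end{proposition}

\begin{proof}
We have $\Gamma_{T_i}\subset\Gamma_h$ and $\E(T_0)\subset\E^h$. So Lemma~\ref{lem:GT} gives a homomorphism $G_{T_0}\to B_h$ with $\zeta_{T_0}\mapsto\delta$.

The space $\E(T_1)$ lies in the wall $\E_A$, and we push it off. There is a continuous function $t:\E(T_1)\to(0,\infty)$, invariant under $\Gamma_{T_1}\times S^1$, such that
\[
w+\lambda A\in\E^h\quad\text{for all }\lambda\in\CC\text{ with }0<|\lambda|\le t(w).
\]
Locally a constant will do, by Proposition~\ref{prop:lattice}(2) and local finiteness of the walls. The requirement is invariant under $\Gamma_{T_1}\times S^1$, which acts properly, so an invariant partition of unity gives $t$. The map $w\mapsto w+t(w)A$ is $\Gamma_{T_1}$-equivariant and induces a homomorphism $G_{T_1}\to B_h$.

To find the image of $\zeta_{T_1}$, fix $w$ and consider the torus
\[
(\theta,\theta')\longmapsto e^{i\theta}w+t(w)e^{i\theta'}A\in\E^h .
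\]
Its $\theta$-circle is the image of $\zeta_{T_1}$, its $\theta'$-circle is a meridian of $\E_A$, and its diagonal is $\delta$. The complement in $\E_A$ of the other walls is connected, so all meridians of $\E_A$ are conjugate. After conjugating the homomorphism, we have $\zeta_{T_1}\mapsto\delta\mu^{-1}$.

Take $G=G_{T_0}*G_{T_1}$ and $\gamma=\zeta_{T_1}^{-2}\zeta_{T_0}^2$. Then $\gamma\in\fr(G)$ by Lemma~\ref{lem:GT}, and $\gamma\mapsto\mu^2$ because $\delta$ is central.
\end{proof}

\section{Deforming the symplectic form}\label{s:deform}

Let $\eta$ be a closed $2$-form of class $h$ supported in $\operatorname{int}M$. Since $h$ vanishes on $H_2(W)$, we can choose $\eta$ to vanish near $W$. Put
\[
\omega_\eps=\omega_0+\eps\eta,\qquad \mathcal G_\eps=\pi_0\Symp(M,\partial M;\omega_\eps).
\]
Let $\mathcal G$ be the group of families $(g_\eps\in\mathcal G_\eps)$, defined for small $\eps>0$, where two families are identified if they agree for all sufficiently small $\eps>0$. All isotopies and primitives in this section are supported in $\operatorname{int}M$.

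\begin{lemma}\label{lem:theta}
Let $\phi\in\Symp(M,\partial M;\omega_0)$ fix $h$. There is a smooth family $\phi_\eps\in\Symp(M,\partial M;\omega_\eps)$, for small $\eps\geq0$, with $\phi_0=\phi$. Its class $\Theta(\phi)\in\mathcal G$ depends only on $[\phi]\in\mathcal G_0$. The map $\Theta$ is a homomorphism on the stabilizer of $h$ in $\mathcal G_0$.
\end{lemma}

\begin{proof}
Write $\phi^*\eta-\eta=d\alpha$. For small $\eps$, the forms $\omega_\eps+t\eps\,d\alpha$, $0\le t\le1$, are symplectic. Moser's argument gives diffeomorphisms $\psi_\eps$, smooth in $\eps$, with $\psi_0=\id$ and $\psi_\eps^*\phi^*\omega_\eps=\omega_\eps$. Take $\phi_\eps=\phi\psi_\eps$.

To compare two families, it suffices to treat one with $\phi_0=\id$. The path $\phi_{t\eps}$ then joins $\id$ to $\phi_\eps$, and the forms $\phi_{t\eps}^*\omega_\eps$ make a loop of cohomologous forms based at $\omega_\eps$. For small $\eps$ this loop is $C^0$-close to $\omega_0$, so it contracts linearly through symplectic forms. By Moser's argument with parameters, $[\phi_\eps]=1$ in $\mathcal G_\eps$.

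The construction in the first paragraph applies uniformly to a path of symplectomorphisms, which gives isotopy invariance. Finally, $\phi_\eps\phi'_\eps$ is a family for $\phi\phi'$.
\end{proof}

\begin{lemma}\label{lem:fragile}
If $L\subset(\operatorname{int}M,\omega_0)$ is a Lagrangian sphere with $h\cdot[L]\neq0$, then $\Theta(\tau_L^2)=1$.
\end{lemma}

\begin{proof}
Let $\beta$ be the pullback to $T^*S^2$ of the area form of $S^2$. Seidel \cite[Proposition 1.1]{Sei} constructs a smooth family $\phi^s$ of compactly supported symplectomorphisms of $(T^*S^2,\omega_{\rm can}+s\beta)$ such that $\phi^0=\tau^2$, and $\phi^s$ is symplectically isotopic to the identity for $s\ne0$. For small $s$, his maps and isotopies can be supported in any prescribed neighborhood of the zero section.

Choose $\eta'$ cohomologous to $\eta$ and equal to $b\beta$ on a Weinstein neighborhood of $L$. The constant $b$ is non-zero by hypothesis. Moser's argument gives a smooth family $\chi_\eps$ with $\chi_0=\id$ and $\chi_\eps^*(\omega_0+\eps\eta')=\omega_\eps$. The family $\chi_\eps^{-1}\phi^{b\eps}\chi_\eps$ represents $\Theta(\tau_L^2)$, and it is trivial in $\mathcal G_\eps$ for small $\eps>0$.
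\end{proof}

\begin{proposition}\label{prop:descend}
There is a homomorphism $B_h\to\mathcal G$ sending $\mu$ to the constant family $\tau_{L_1}^2$.
\end{proposition}

\begin{proof}
The space $\E^\circ$ is obtained from $\E^h$ by deleting the walls $\E_r$ with $r\cdot h\ne0$. By general position, $\pi_1^{\Gamma_h}(\E^\circ)\to B_h$ is surjective, and its kernel is generated by the meridians of those walls. By \eqref{eq:rho} and Lemma~\ref{lem:fragile}, $\Theta\circ\rho$ kills these meridians, so it descends to $B_h$. The twist $\tau_{L_1}$ is supported where $\eta=0$, so it preserves every $\omega_\eps$. Now use \eqref{eq:mu}.
\end{proof}

\section{Non-triviality of the twists}\label{s:floer}

In this section $(X,\omega)$ is a closed symplectic $4$-manifold with $b^+(X)>1$, and $W\subset X$ is a symplectically embedded $A_3$ Milnor fiber with chain $L_1,L_2,L_3$. We assume:
\begin{equation}\label{eq:minusone}
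C\cdot L_i=0\text{ for all $i$ and every smoothly embedded sphere $C\subset X$ with }C\cdot C=-1.
\end{equation}

\begin{proposition}\label{prop:free}
The elements $\tau_{L_1}^4,\tau_{L_2}^4$ generate a free subgroup of rank two in $\pi_0\Symp(X,\omega)$.
\end{proposition}

Inside $W$ this follows from \cite{KS}. To carry it over to $X$, we must control the holomorphic curves that leave $W$.

\subsection{Confining holomorphic curves}

Let $\varphi^t$ be the Liouville flow of $W$, and put $W_k=\varphi^{-k}(W)$ and $Z=\bigcap_kW_k$. The complement of $Z$ in the completion of $W$ is the symplectization of the link of $A_3$. This is $(\CC^2\setminus0)/C_4$, where $C_4\subset SU(2)$ is cyclic of order four and $\varphi^t$ acts by scaling. After shrinking $W$ and moving the $L_i$ inward by the flow, we may assume that $W\setminus Z$ is the quotient of a punctured round ball.

Collapsing $Z$ to a point $p$ gives a symplectic orbifold $X_0$. Let $\widetilde X$ be its minimal resolution. By simultaneous resolution, $\widetilde X$ is diffeomorphic to $X$, in such a way that the exceptional curves span the same sublattice as the $L_i$.

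Let $J$ be an $\omega$-compatible almost complex structure on $X\setminus Z$ that is standard on $W\setminus Z$. It extends to a structure $\widetilde J$ on $\widetilde X$, integrable near the exceptional curves. Gluing in a K\"ahler form there gives a symplectic form on $\widetilde X$ compatible with $\widetilde J$.

\begin{lemma}\label{lem:spheres}
If $J$ is generic on $X\setminus W$, then every non-constant $\widetilde J$-holomorphic sphere not contained in the exceptional locus is disjoint from that locus and has positive Chern number.
\end{lemma}

\begin{proof}
It suffices to treat a simple sphere $C$. By the maximum principle it enters $X\setminus W$. So it is regular for generic $J$, and the dimension formula gives $c_1(C)\ge1$ \cite[Chapter 3]{MS}.

Taubes \cite{Tau94,Tau96} proved that on a closed symplectic $4$-manifold with $b^+>1$, for any compatible almost complex structure, the canonical class is dual to a finite, possibly empty, sum of holomorphic curves with positive multiplicities. This sum pairs negatively with $C$, so $C\cdot C<0$ by positivity of intersections. The adjunction inequality $c_1(C)\le C\cdot C+2$ is then an equality, and $C$ is embedded with $C\cdot C=-1$. By \eqref{eq:minusone} and positivity of intersections, $C$ misses the exceptional curves.
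\end{proof}

Fix such a $J$.

\begin{lemma}\label{lem:confine}
Given $E>0$, the following holds for all large $k$. Let $u$ be a smooth map of a sphere, disc or strip to $X$, with $u^*\omega\ge0$ and $\int u^*\omega\le E$, which is $J$-holomorphic over $X\setminus W_k$. Suppose that $u$ maps the boundary and a neighborhood of the ends, if any, into $W_k$. If the image of $u$ meets $W_k$, then it lies in $W_k$.
\end{lemma}

\begin{proof}
By the maximum principle, it is enough to show that the image lies in $\operatorname{int}W$. Otherwise there are such maps $u_k$, with $k\to\infty$, meeting both $W_k$ and $\partial W$.

We use Fish's target-local compactness theorem \cite{Fish}. It states that compact $J$-holomorphic curves of bounded area and genus in a compact almost Hermitian manifold, with boundary in its boundary and no constant components, have a subsequence that converges in the Gromov sense after an arbitrarily small trimming near the boundary. Apply it to the parts of the $u_k$ over $X\setminus\operatorname{int}W_j$, for generic real values $j\to\infty$, and take a diagonal subsequence.

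The limits are nodal curves whose components have genus zero. Their images form a closed $J$-holomorphic curve $C\subset X_0\setminus\{p\}$ of finite area. Each $u_k$ with $k>j$ meets $\partial W_j$, so $C$ accumulates at $p$. By the Remmert--Stein theorem in the orbifold chart, $C\cup\{p\}$ is analytic at $p$. Choose an irreducible component through $p$, and let $N$ be its normalization.

For large $j$, the part of $N$ outside $W_j$ is the complement of finitely many discs. By the convergence above, it has a finite branched covering by a planar surface. Pullback under such a covering multiplies the cup product on compactly supported $H^1$ by the degree, and this product vanishes on a planar surface. Hence $N$ is a sphere. The map $N\to X_0$ lifts to a non-constant $\widetilde J$-holomorphic sphere that meets the exceptional locus without lying in it. This contradicts Lemma~\ref{lem:spheres}.
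\end{proof}

\subsection{Lagrangian intersections}

\begin{lemma}\label{lem:displace}
Let $K_0,K_1\subset\operatorname{int}W$ be Lagrangian spheres whose Floer homology in $W$, with $\Z/2$ coefficients, is non-zero. Then no Lagrangian isotopy in $X$ moves $K_0$ off $K_1$.
\end{lemma}

\begin{proof}
We follow \cite{Che,Oh}. We may assume that $K_0$ and $K_1$ are transverse. Suppose that such an isotopy exists. It is induced by a Hamiltonian isotopy, since $K_0$ is a sphere. Put $K_i^k=\varphi^{-k}(K_i)$. The isotopy $\varphi^{-t}(K_i)$ is generated by a Hamiltonian of oscillation $O(e^{-t})$. Hence $K_0^k$ can be moved off $K_1^k$ by a Hamiltonian $H$ satisfying
\[
\int_0^1(\max H_t-\min H_t)\,dt\le E_1,
\]
with $E_1$ independent of $k$.

Choose a family of compatible almost complex structures on $W$, standard near $\partial W$ and regular for the Floer complex of $(K_0,K_1)$. Transport it to $W_k$ by the flow and extend it by $J$, obtaining a family $J_t$ on $X$. By exactness, a strip in $W_k$ joining $x,y\in K_0^k\cap K_1^k$ has area equal to the action difference $a(x,y)$. We have $|a(x,y)|\le E_2$ with $E_2$ independent of $k$. Fix $k$ as in Lemma~\ref{lem:confine} for $E=E_1+E_2+1$. For holomorphic curves in $X$ of area at most $E$ we then know:
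\begin{enumerate}
\item[(a)] Floer strips lie in $W_k$. In particular they are regular.
\item[(b)] Discs with boundary on $K_0^k$ or $K_1^k$ lie in $W_k$, so they are constant.
\item[(c)] Non-constant $J_t$-spheres miss $W_k$, so they have positive Chern number by Lemma~\ref{lem:spheres}.
\end{enumerate}

Let $\beta_R:\R\to[0,1]$, $R\ge0$, be the usual family of compactly supported bump functions: $\beta_0=0$, each $\beta_R$ first increases and then decreases, and $\beta_R=1$ on $[-R,R]$ for $R\ge1$. Consider pairs $(R,u)$, where $u:\R\times[0,1]\to X$ has boundary on $K_0^k$ and $K_1^k$, has limits $x$ and $y$, and satisfies
\[
\partial_su+J_t\big(\partial_tu-\beta_R(s)X_{H_t}(u)\big)=0,\qquad\int u^*\omega=a(x,y).
\]
Add a small generic Hamiltonian perturbation, compactly supported in the strip and vanishing at $R=0$, so that the parametrized equation is regular in all homotopy classes for $R>0$. The standard energy estimate bounds the energy of these solutions by $E$. There are none for large $R$, because $H$ has no time-one chord from $K_0^k$ to $K_1^k$.

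By (b) there is no disc bubbling. By (c) a sphere bubble lowers the dimension by at least two, so none occurs in the moduli spaces of dimension at most one. By (a) the strips that break off are those of the Floer complex in $W_k$, and the area condition is preserved under breaking and gluing.

Let $\mathfrak h$ count the zero-dimensional moduli spaces. The ends of the one-dimensional spaces are the constant strips at $R=0$ and the once-broken solutions. Thus $\id=\partial\mathfrak h+\mathfrak h\partial$ on the Floer complex of $(K_0^k,K_1^k)$ in $W_k$. This complex is isomorphic to that of $(K_0,K_1)$ in $W$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
We recall the results of Khovanov--Seidel \cite[Theorem 1.3 and \S6]{KS}. The braid group $\mathrm{Br}_4$ maps to $\pi_0\Symp(W,\partial W)$ by $\sigma_i\mapsto\tau_{L_i}$. An embedded arc $c$ joining two of four marked points in a disc determines a Lagrangian sphere $L_c\subset W$, and disjoint arcs give disjoint spheres. A braid $b$ carries $L_c$ to $L_{b(c)}$ up to Lagrangian isotopy. Finally, $\dim HF(L_c,L_{c'})$ is twice the geometric intersection number of $c$ and $c'$, where a common endpoint counts $1/2$.

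Suppose that $b$ is trivial in $\pi_0\Symp(X,\omega)$, and let $c$ be an arc. Choose arcs $c',c''$ joining the other two marked points, whose union is a simple closed curve enclosing $c$. In $X$, the sphere $L_{b(c)}$ is Lagrangian isotopic to $L_c$, which misses $L_{c'}$ and $L_{c''}$. By Lemma~\ref{lem:displace}, $b(c)$ has intersection number zero with $c'$ and $c''$. It can therefore be isotoped into the disc they bound, so it is isotopic to $c$. Hence $b$ commutes with all half twists, and is central.

The elements $\sigma_1^4,\sigma_2^4$ generate a free group of rank two, because their images
$\left(\begin{smallmatrix}1&4\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-4&1\end{smallmatrix}\right)$
under $\mathrm{Br}_4\to\mathrm{Br}_3\to SL_2(\Z)$ do. This free group has trivial center, so it injects into $\pi_0\Symp(X,\omega)$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

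\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $\eta$ as in Section~\ref{s:deform}. Propositions~\ref{prop:group} and~\ref{prop:descend} give a homomorphism $G\to\mathcal G$ sending $\gamma$ to the constant family $\tau_{L_1}^4$. Fix a finite presentation of $G$, and choose families representing the images of the generators. The defining relations and the equation $\gamma\mapsto\tau_{L_1}^4$ are finitely many identities in $\mathcal G$. So they all hold in $\mathcal G_\eps$ once $\eps>0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After rescaling, $\omega|_M=\omega_0$. Take $\eta$ and $\eps$ as in Theorem~\ref{thm:local}. Extension by the identity gives a homomorphism
\[
G\to\pi_0\Symp(X,\omega+\eps\eta),\qquad\gamma\mapsto\tau_{L_1}^4 .
\]
Hence $\tau_{L_1}^4$ lies in the finite residual. By Malcev's theorem, finitely generated linear groups over any field are residually finite. So every finite-dimensional linear representation of $G$ kills $\gamma$, and every such representation of $\pi_0\Symp(X,\omega+\eps\eta)$ kills $\tau_{L_1}^4$. The braid relation makes $\tau_{L_2}$ conjugate to $\tau_{L_1}$. This proves (2).

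For (1) we apply Proposition~\ref{prop:free} to $(X,\omega+\eps\eta)$. The embedding of $W$ is still symplectic, and $b^+(X)\ge b^+(M)=2$. It remains to check \eqref{eq:minusone}. The set of Seiberg--Witten basic classes of $X$ is finite and is preserved by orientation-preserving diffeomorphisms. By \eqref{eq:rho}, every element of $\Gamma$ is realized by a diffeomorphism supported in $M$. Every non-zero vector of $\Lambda$ has infinite $\Gamma$-orbit, so all basic classes vanish on $M$.

Now let $C\subset X$ be a smoothly embedded sphere of square $-1$. The canonical class $K$ is basic \cite{Tau94}. The reflection in $C$ is realized by a diffeomorphism, so $K+2(K\cdot C)\,\mathrm{PD}[C]$ is also basic. As $K\cdot C$ is odd, $\mathrm{PD}[C]$ vanishes on $M$, which gives \eqref{eq:minusone}.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{Hypersurfaces and elliptic surfaces}

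Embeddings of $M$ come from degenerations, by the following standard argument.

\begin{lemma}\label{lem:degenerate}
Let $\pi:\mathcal X\to D$ be a projective family of surfaces over a disc, smooth over $D\setminus\{0\}$, with a relatively ample line bundle $\mathcal L$. Suppose that $\pi=x^2+y^3+z^7$ in a holomorphic chart centered at a smooth point of $\mathcal X$. Then for small $t\neq0$ the fiber $X_t$, with a suitable K\"ahler form in the class $c_1(\mathcal L)$, contains $M$ inside this chart.
\end{lemma}

\begin{proof}
Take a K\"ahler form on $\mathcal X$, induced by a projective embedding, which represents $c_1(\mathcal L)$ on the fibers. Write $\xi=(x,y,z)$. After subtracting a pluriharmonic function, a local potential satisfies $\psi\ge2c|\xi|^2$ near the origin, for some $c>0$. Replace $\psi$ by a regularized maximum of $\psi$ and $c|\xi|^2+c'$, with $c'>0$ small. The new K\"ahler form is a multiple of the standard one on a small ball. For small $t\neq0$, the part of $X_t$ in this ball is the Milnor fiber.
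\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For $m\ge4$ consider the polynomial of degree $m$
\[
g_m=\big((x+z^2)^2+x^3z\big)\big(1+q(x,z)\big)+y^3+y^m ,
\]
where $q=0$ if $m=4$, and $q$ is a general homogeneous polynomial of degree $m-4$ otherwise. The top-degree part of $g_m$ defines a smooth plane curve. So the projective closure of $\{g_m=t\}$ is smooth for small $t\neq0$.

In the coordinates $x'=x+z^2$ and $z$, the first summand is $x'^2-z^7$ plus terms of higher weighted degree. It is thus an $A_6$ germ, and $g_m$ is right equivalent at the origin to $x^2+y^3+z^7$. By Lemma~\ref{lem:degenerate} and Moser's theorem, every smooth surface of degree $m$ contains $M$.

For $E(n)$, $n\geq2$, use the Weierstrass fibrations over the $z$-line given by
\begin{equation}\label{eq:weierstrass}
x^2+y^3+z^7+z^{6n}=t .
\end{equation}
Let $\sigma$ be the section and $\mathsf f$ the fiber class. All elliptic fibers are irreducible, so $\sigma+(n+1)\mathsf f$ is ample on each member by the Nakai--Moishezon criterion. Lemma~\ref{lem:degenerate} applies at the origin. In both cases we conclude by Theorem~\ref{thm:main}.
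\end{proof}

\subsection{Polarized $K3$ surfaces}

We refer to \cite{Huy} for the Torelli theorems and the description of $\mathcal M_{2d}$ by periods. Let $X$ be the $K3$ surface \eqref{eq:weierstrass} with $n=2$. Give it the K\"ahler form $\omega$ from Lemma~\ref{lem:degenerate}, so that $[\omega]=\sigma+3\mathsf f$ and $[\omega]^2=4$. The copy of $M$ misses the section and a fiber. Hence
\[
H^2(X;\Z)=\Lambda'\oplus\Lambda,\qquad\Lambda'=\langle\sigma,\mathsf f\rangle\oplus E_8 .
\]

Given a large $d$, let $a$ be the least positive integer with $4a^2+h^2\ge2d$. The lattice $E_8$ represents every even non-positive integer. So there is $v$ in the $E_8$ summand of $\Lambda'$ with $-v^2=4a^2+h^2-2d<8a$. Put
\[
\kappa=a[\omega]+v+h .
\]
Then $\kappa^2=2d$, and $\kappa$ is primitive because $h$ is. Since $|v^2|<8a$, we have $\kappa/a\to[\omega]$ as $d\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:K3}(1)]
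Represent the classes $v\in\Lambda'_\R$ by closed forms $\nu_v$ that vanish on $M$ and depend linearly on $v$. For large $d$, the form $\omega+\nu_v/a$ is symplectic and agrees with $\omega$ on $M$. So Theorem~\ref{thm:main} applies to it with $\eps=1/a$, and its conclusions hold for
\[
\omega_d=\omega+(\nu_v+\eta)/a .
\]
These forms have class $\kappa/a$ and converge to $\omega$.

By the local Torelli theorem, there are complex structures in the Kuranishi family of $X$, converging to the given one, for which $\kappa$ has type $(1,1)$. By Kodaira--Spencer stability, this family carries K\"ahler metrics depending smoothly on the parameter and extending the given one. The harmonic representatives $\omega_d'$ of $\kappa/a$ have type $(1,1)$ and converge to $\omega$. So they are K\"ahler for large $d$, and $(X,a\omega_d')$ is a polarized $K3$ surface of degree $2d$. The segment from $\omega_d$ to $\omega_d'$ consists of cohomologous symplectic forms. Moser's theorem finishes the proof.
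\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K3}(2)]
Let $\D$ be the contractible space of positive planes in $\kappa^\perp\subset H^2(X;\R)$. Let $\D^\circ$ be the complement of the walls of all roots $r\in H^2(X;\Z)$ orthogonal to $\kappa$. Then $\pi_1(\mathcal M_{2d})=\pi_1^{\Gamma_\kappa}(\D^\circ)$, where $\Gamma_\kappa$ consists of the isometries that fix $\kappa$ and preserve the orientation of these planes. Extension by the identity on $\Lambda'$ embeds $\Gamma_{T_1}$ in $\Gamma_\kappa$.

We claim that for large $d$ no root $r\perp\kappa$ has $r_{T_1}^2<0$. For such a root, $\bar r=r-r_{T_1}$ lies in a fixed lattice in the Lorentzian space $T_1^\perp\subset H^2(X;\R)$. It has square greater than $-2$ and is orthogonal to $\kappa/a$. Only finitely many lattice vectors of square greater than $-2$ are orthogonal to some point of a small compact neighborhood of $[\omega]$ in this space. So for large $d$ we have $\bar r\perp[\omega]$. The component $r'\in\Lambda'$ of $r$ then lies in a negative definite even lattice, and $r'^2\ge\bar r^2>-2$. Thus $r'=0$, so $r\in\Lambda$ and $r\perp h$. This contradicts Proposition~\ref{prop:lattice} and proves the claim.

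Consequently, the only walls that meet the planes of $T_1$ are those of the finitely many roots orthogonal to both $T_1$ and $\kappa$. One of these roots is $A$. Choose a real vector $n$ orthogonal to $T_1$ and $\kappa$, but to none of these roots. As in the proof of Proposition~\ref{prop:group}, for a small invariant function $t$ the plane spanned by the real and imaginary parts of $w+t(w)n$ defines a $\Gamma_{T_1}$-equivariant map $\E(T_1)\to\D^\circ$. This gives a homomorphism $G_{T_1}\to\pi_1(\mathcal M_{2d})$.

The image of $\zeta_{T_1}$ is the loop of planes given by $w+t(w)e^{-i\theta}n$. Since $(w+\lambda n)\cdot A=\lambda\,(n\cdot A)$, this loop has linking number $\pm1$ with the wall of $A$ in $\D$. It therefore has infinite order in $\pi_1(\D^\circ)\subset\pi_1(\mathcal M_{2d})$. Its square lies in the finite residual by Lemma~\ref{lem:GT}.
\end{proof}

\end{document}
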